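\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\E}{\mathbb{E}}
\newcommand{\db}{\bar\partial}
\newcommand{\Av}{\operatorname{Av}}
\begin{document}

\title{On the charge and statistics of the Laughlin quasi-electron states}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the norm of Laughlin's wave function for any fixed number of quasi-electrons and quasi-holes at filling $1/m$, $m\ge2$. The result holds up to a factor which is bounded uniformly in the number of electrons and in the bulk positions of the quasi-particles. Neither screening nor a spectral gap is assumed. The terms which distinguish the quasi-electron integral from the quasi-hole integral are shown to reverse the sign of the logarithmic interaction. It follows that a quasi-electron carries $1/m$ of the electron charge, and that the exchange phase, averaged logarithmically over the separation, is $\pi/m$. The one-dimensional statistics parameter is $-1/m$. The mutual phase of a quasi-electron and a quasi-hole depends on which of the two is moved.
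\end{abstract}

\section{Introduction}

Laughlin proposed wave functions for both kinds of charged excitation of the quantum Hall fluid at filling $1/m$ \cite{L}. These excitations are expected to be anyons \cite{LM,Hal}, and for the quasi-holes this was derived from the Berry phase by Arovas, Schrieffer and Wilczek \cite{ASW}. Kj{\o}nsberg and Leinaas \cite{KL} mapped the states of one and two quasi-holes onto states of anyons in the lowest Landau level. Their input was the norm of the hole states, which they took from the plasma analogy.

For quasi-electrons the construction of ref.\cite{KL} could not be completed. The normalization integral contains additional terms, and its integrand is not positive. At $m=1$ these terms remove the whole Berry phase, and their effect for $m>1$ was left open. Kj{\o}nsberg and Myrheim \cite{KM} computed the phases for $m=3$ and up to 200 electrons. They found that the additional terms change the sign of the statistics parameter, but could not decide whether it approaches $1/3$, or any value at all. Jeon and Jain later found finite size corrections of order $1/N$ in this phase \cite{JJ}. Nardin, Ardonne and Mazza \cite{NAM} obtained the value $1/m$ from a spin-statistics relation which assumes screening, together with Monte Carlo values of the spin. They also found that this spin is not that of the anti-particle of the quasi-hole, and in ref.\cite{NM} this was traced to a tail of the quasi-electron which reaches the edge. We know of no proof of the charge or the statistics of these states.

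Rigorous work has concerned positive weights. For $m=1$ the hole norms are determinants, and their asymptotics is known precisely \cite{LLR}. For general $m$ there are local laws \cite{BBNY,AS}, microscopic density bounds \cite{Th}, and estimates of exponential moments of the smoothed potential \cite{LLZ,Pe}. Such estimates do not by themselves exclude a cancellation like the one at $m=1$.

The purpose of this paper is to settle the question of ref.\cite{KL} for every $m\ge2$, odd or even. We omit the Gaussian factors from the wave functions and use
\[
\|F\|^2=\frac1{N!}\int|F|^2\prod_{i=1}^Nd\lambda(z_i),\qquad d\lambda(z)=\frac1\pi e^{-|z|^2}d^2z .
\]
Let $\Delta_N=\prod_{i<j}(z_j-z_i)$. The state with quasi-electrons at $w_1,\dots,w_n$ and quasi-holes at $\eta_1,\dots,\eta_{n'}$ is
\begin{equation}
\Psi=\prod_{i=1}^N\prod_{j=1}^n(\partial_{z_i}-\bar w_j)\;\prod_{i=1}^N\prod_{k=1}^{n'}(z_i-\eta_k)\;\Delta_N^m ,\label{Psi}
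\end{equation}
where the derivatives act on everything to their right. The droplet is the disc $D$ of radius $R=\sqrt{mN}$ around the origin. We write $\jb z=(1+|z|^2)^{1/2}$ and $\kappa_N=N(\log R^2-1)$.

\medskip\noindent{\bf Theorem.} {\em Fix $m\ge2$, $n,n'\ge0$ and $0<\epsilon<1$. For all sufficiently large $N$, and all $|w_j|,|\eta_k|\le(1-\epsilon)R$, coinciding points included,
\begin{align}
\log\frac{\|\Psi\|^2}{\|\Delta_N^m\|^2}={}&(n+n')\kappa_N+\frac{(n+n')^2-2n^2}{m}\log R\nonumber\\
&+\frac1m\sum_j|w_j|^2+\frac1m\sum_k|\eta_k|^2+\frac2m\sum_{j<k}\log\jb{w_j-w_k}\nonumber\\
&-\frac2m\sum_{j<k}\log\jb{\eta_j-\eta_k}-\frac2m\sum_{j,k}\log\jb{w_j-\eta_k}+O(1).\label{main}
\end{align}
The error is bounded by a constant depending only on $m,n,n'$ and $\epsilon$.}
\medskip

The essential point is the positive sign of the interaction between quasi-electrons. For $m=1$ the statement is false, since for $n'=0$ one then has $\Psi=\prod_j(-\bar w_j)^N\Delta_N$.

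Section 2 treats point charges in the plasma. This is preparatory, but we derive it in full because we need charges of both signs and a bounded error. Section 3 contains the main step, which is a pair of matching bounds for the quasi-electrons. The Berry phases are discussed in section 4, and two local estimates are proved in an appendix.

\section{Point charges in the plasma.}

We first state the local properties of the plasma which will be needed. We then show that the free energy of a set of inserted charges, with the Coulomb energy subtracted, is almost convex and almost periodic in the charges. Such a function is bounded.

\subsection{Local properties.}

For a real function $u$ let
\[
Z_N[u]=\frac1{N!}\int|\Delta_N|^{2m}e^{\sum_iu(z_i)}\prod_id\lambda(z_i),
\]
and let $\E_u$ be the expectation in the corresponding probability distribution. We call a continuous $u$ {\em admissible} if
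\begin{equation}
|u(z)-u(z')|\le A\log(2+|z-z'|)\qquad\text{for all }z,z'.\label{adm}
\end{equation}
Points with $|x|\le(1-\epsilon)R$ are said to be in the {\em bulk}. Positive constants $c,C$ and errors $O(1)$ may depend on $m$, $A$, $\epsilon$ and on bounds for the number and size of the charges, but not on $N$ or the positions. We write $a\asymp b$ for $cb\le a\le Cb$, and $N$ is always large. When $N$ or a bulk point is changed by a bounded amount, $\epsilon$ is tacitly decreased.

Fix a smooth radial probability density $\chi$, supported in the unit disc and positive for $|z|\le1/2$. The potential of a smeared charge is
\[
\ell=\chi*\log|\cdot|^2,\qquad \ell_x(z)=\ell(z-x).
\]
It satisfies $\ell(z)\ge\log|z|^2$, with equality for $|z|\ge1$. Also $\ell(z)=\log\jb z^2+O(1)$ and $|\nabla^k\ell|\le C_k\jb z^{-k}$ for $k\ge1$. Hence $\ell_x$ is admissible, uniformly in $x$.

The following two statements are proved in the appendix for every admissible $u$.

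\medskip\noindent{\em Neutrality.} If $\varphi$ is $C^1$ and $|\nabla\varphi(z)|\le\sum_j\jb{z-x_j}^{-3}$, with $|x_j|\le R+1$, then
\begin{equation}
\E_u\sum_i\varphi(z_i)=\frac1{\pi m}\int_D\varphi\,d^2z+O(1).\label{neut}
\end{equation}

\noindent{\em Insertion of an electron.} For $|x|\le R+1$,
\begin{equation}
Z_N[u]\asymp e^{u(x)-|x|^2}Z_{N-1}[u+m\ell_x].\label{ins}
\end{equation}

The one-particle density at $x$ equals
\[
\pi^{-1}e^{u(x)-|x|^2}Z_{N-1}[u+m\log|\cdot-x|^2]/Z_N[u].
\]
Since $\log|\cdot|^2\le\ell$, (\ref{ins}) shows that it is at most $C$ for $|x|\le R+1$.

\subsection{Convexity in the charges.}

Place real charges $q_j$ at points $x_j\in D$, and put $u_q=\sum_jq_j\ell_{x_j}$. The second derivative of $\log Z_N[u_q]$ in a direction $t$ is the variance of $\Sigma=\sum_iu_t(z_i)$ under $\E_{u_q}$. We bound it from below by means of the basic identity of the $L^2$ theory of $\db$ \cite{Hor}.

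Let $V=|z|^2-u_q$ and $\xi=\db u_t$. The adjoint of $\db_i$ for the weight $e^{-\sum_kV(z_k)}$ is $\delta_i=-\partial_i+\partial V(z_i)$, and $[\db_k,\delta_i]=\delta_{ik}\,\partial\db V(z_i)$. Define
\[
Y=\Delta_N^{-m}\sum_i\delta_i\big(\xi(z_i)\Delta_N^m\big).
\]
Because $\Delta_N^m$ is holomorphic, integration by parts and the commutation relation give
\[
\E Y=0,\qquad \E\,Y\Sigma=\E\sum_i|\xi(z_i)|^2,\qquad
\E|Y|^2=\E\sum_i\big(|\xi|^2\partial\db V+|\db\xi|^2\big)(z_i).
\]
Expanding $\E|\Sigma-\E\Sigma-Y|^2\ge0$ we obtain
\[
\operatorname{Var}\Sigma\ge\E\sum_i\big(|\xi|^2+|\xi|^2\partial\db u_q-|\db\xi|^2\big)(z_i).
\]
Each of the three functions has a gradient bounded by $C|t|^2\sum_j\jb{z-x_j}^{-3}$. The last two have integrals bounded in modulus by $C|t|^2$. By (\ref{neut}),
\begin{equation}
\operatorname{Var}\Sigma\ge\frac1{\pi m}\int_D|\db u_t|^2d^2z-C|t|^2.\label{var}
\end{equation}

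For $a,b$ in the bulk we have
\begin{equation}
\frac1\pi\int_D\db\ell_a\,\partial\ell_b\,d^2z=\log\frac{R^2}{\jb{a-b}^2}+O(1).\label{gram}
\end{equation}
Indeed, the region $|z-a|\le2\jb{a-b}$ contributes $O(1)$, and outside it the integrand is $|z-a|^{-2}(1+O(\jb{a-b}/|z-a|))$. For $a=b$ anywhere inside $D$ the left side is at least $\log(R-|a|)^2$.

Now define
\begin{align}
{\cal E}_N(q)&=\sum_jq_j\Big(\kappa_N+\frac{|x_j|^2}m\Big)+\frac1{2m}\sum_{j,k}q_jq_k\log\frac{R^2}{\jb{x_j-x_k}^2},\label{En}\\
G_N(q)&=\log Z_N[u_q]-\log Z_N[0]-{\cal E}_N(q).\nonumber
\end{align}
Then $G_N(0)=0$. For bulk points, (\ref{var}) and (\ref{gram}) show that $G_N(q)+C|q|^2$ is convex on any fixed cube. For a single charge at any interior point $x$ of $D$ they give
\begin{equation}
G_N''(q)\ge-C\Lambda(x),\qquad \Lambda(x)=1+\log\frac R{R-|x|}.\label{edge}
\end{equation}

\subsection{The normalization of the hole states.}

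Let $e_j$ be the $j$th unit vector. From (\ref{En}),
\begin{align*}
{\cal E}_N(q+me_j)-{\cal E}_N(q)&=m\kappa_N+|x_j|^2+m\log R+\sum_kq_k\log\frac{R^2}{\jb{x_j-x_k}^2},\\
{\cal E}_{N+1}(q)-{\cal E}_N(q)&=\sum_kq_k\log R^2+O(1).
\end{align*}
Combining this with (\ref{ins}), applied to $N+1$ particles at $x=x_j$, we get
\begin{equation}
G_{N+1}(q)=G_N(q+me_j)-\mu_N+O(1),\label{shift}
\end{equation}
where
\[
\mu_N=\log\frac{Z_{N+1}[0]}{Z_N[0]}-m\kappa_N-m\log R .
\]
This does not require the points to be in the bulk.

We next show that $\mu_N$ is bounded. For a single charge at $x$, (\ref{shift}) gives $G_N(m)=\mu_N+O(1)$ and $G_N(-m)=-\mu_{N-1}+O(1)$. Together with (\ref{edge}) this implies
\begin{equation}
\mu_{N-1}-C\Lambda(x)\le mG_N'(0)\le\mu_N+C\Lambda(x),\label{sand}
\end{equation}
where $G_N'(0)=\E_0\sum_i\ell_x(z_i)-\kappa_N-|x|^2/m$. We average over $x\in D$. The mean of $\Lambda$ is a constant. The mean of $\log|z-x|^2$ is $\log R^2-1+Q(z)/R^2$, with
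\begin{equation}
Q(z)=\begin{cases}|z|^2,&|z|\le R,\\ R^2+R^2\log(|z|^2/R^2),&|z|>R.\end{cases}\label{Q}
\end{equation}
Since $0\le\nabla^2Q\le4$, we have $0\le\chi*Q-Q\le1$. The mean of $G_N'(0)$ is therefore
\[
R^{-2}\,\E_0\sum_iQ(z_i)-N/2+O(1).
\]
By homogeneity of $\Delta_N^m$, $\E_0\sum_i|z_i|^2=N+mN(N-1)/2$. The remainder $\zeta=|z|^2-Q$ satisfies
\begin{equation}
0\le\zeta(z)\le(|z|^2-R^2)_+^2/2R^2.\label{zeta}
\end{equation}
The ground state occupies only orbitals $z^l$ with $l+1\le R^2$. In such an orbital $|z|^2$ has mean and variance $l+1$, so the mean of $\zeta$ is at most $1/2$. Hence $\E_0\sum_i\zeta(z_i)\le N/2$, and the mean of $G_N'(0)$ is $O(1)$. Now (\ref{sand}) gives $\mu_{N-1}\le C$ and $\mu_N\ge-C$ for all large $N$, so that $\mu_N=O(1)$.

Repeated use of (\ref{shift}) shows that $G_N=O(1)$ at the vertices of any fixed cube $|q_j|\le km$, with $k$ an integer. For bulk points, convexity of $G_N+C|q|^2$ then gives $G_N\le C$ throughout the cube. It also gives $G_N(q)\ge-G_N(-q)-C$. We have thus proved that, for bulk charges of either sign,
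\begin{equation}
\log Z_N[u_q]=\log Z_N[0]+{\cal E}_N(q)+O(1).\label{plasma}
\end{equation}

For $q_j\ge0$ the smearing may be removed:
\begin{equation}
Z_N\Big[\sum_jq_j\log|\cdot-x_j|^2\Big]\asymp Z_N[u_q].\label{point}
\end{equation}
The upper bound follows from $\log|\cdot|^2\le\ell$. The lower bound follows from Jensen's inequality under $\E_{u_q}$, since the density is bounded and $\ell-\log|\cdot|^2$ is integrable with compact support. This proves the theorem for $n=0$.

\section{Quasi-electrons.}

We now assume $n\ge1$ and put
\[
g(z)=\prod_j(z-w_j),\qquad g^*(\partial)=\prod_j(\partial-\bar w_j),\qquad h(z)=\prod_k(z-\eta_k).
\]
With $u_g=\sum_j\ell_{w_j}$ and $u_h=\sum_k\ell_{\eta_k}$ we define
\[
W(t)=Z_N[tu_g+u_h],\qquad J=\frac1m\sum_{j,k}\log\frac{R^2}{\jb{w_j-w_k}^2}.
\]
In the two subsections we show that
\begin{equation}
c\,\frac{W(0)^2}{W(-1)}\le\|\Psi\|^2\le C\,W(1)\,e^{-J}.\label{two}
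\end{equation}
By (\ref{plasma}), $\log W(t)$ is, up to $O(1)$, a quadratic polynomial with leading term $Jt^2/2$. The two sides of (\ref{two}) are therefore comparable. Inserting (\ref{En}) in $\log W(1)-J$ gives (\ref{main}).

\subsection{The upper bound.}

The adjoint of $g^*(\partial)$ is multiplication by $g$. Moving the derivatives to the left in $g(z)g^*(\partial)$ gives
\begin{equation}
\|\Psi\|^2=\frac1{N!}\int|\Delta_N|^{2m}\prod_if(z_i)|h(z_i)|^2d\lambda(z_i),\qquad f=\sum_{k=0}^n\frac{(-1)^k}{k!}|g^{(k)}|^2.\label{signed}
\end{equation}
For $n=1,2$ and $h=1$ these are the integrals of ref.\cite{KL}. We claim that, for a sufficiently large constant $C_1$,
\begin{equation}
|f|\le e^{u_g+v},\qquad v=-|\db u_g|^2+C_1\sum_j\jb{z-w_j}^{-3}.\label{fv}
\end{equation}
Let $d=\min_j|z-w_j|$. If $d$ exceeds a suitable constant, then $e^{u_g}=|g|^2$, $|\db u_g|=|g'/g|\le1$, and
\[
|f|/|g|^2\le1-|g'/g|^2+Cd^{-4}\le\exp\big(-|g'/g|^2+Cd^{-4}\big).
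\]
If $d$ is below that constant, then $|f|\le C\prod_j\jb{z-w_j}^2\le Ce^{u_g}$ and $|\db u_g|\le C$, and the last term of $v$ absorbs the constants. This proves (\ref{fv}).

Thus $\|\Psi\|^2\le Z_N[u]$ with $u=u_g+u_h+v$. The function $v$ is bounded, so $u$ is admissible, and $|\nabla v|\le C\sum_j\jb{z-w_j}^{-3}$. Jensen's inequality, (\ref{neut}) and (\ref{gram}) give
\[
\log\frac{Z_N[u]}{W(1)}\le\E_u\sum_iv(z_i)=\frac1{\pi m}\int_Dv\,d^2z+O(1)=-J+O(1).
\]
This is the upper bound in (\ref{two}).

\subsection{The lower bound.}

Because $f$ changes sign, (\ref{signed}) is of no use for a lower bound. Instead we estimate the overlap of $\Psi$ with a state in which each quasi-electron is replaced by two electrons and $2m-1$ quasi-holes. Quasi-electrons built from one electron and $m-1$ quasi-holes appear in ref.\cite{BNSO}. The second electron is needed in the following algebraic fact, which is the only place where $m\ge2$ is used.

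\medskip\noindent{\bf Lemma.} {\em Divide the variables $s_a$ into groups, and let $\Delta_{(c)}$ be the Vandermonde determinant of the $k_c$ variables in group $c$. For $a$ in group $c$, let $b_a$ be a nonzero polynomial of degree less than $k_c$. If $F\not\equiv0$ is entire and divisible by $\prod_c\Delta_{(c)}^2$, then $\prod_ab_a(\partial_a)F\not\equiv0$.}
\medskip

To prove this, write the homogeneous part of $F$ of lowest degree as $F_0=F_1\prod_c\Delta_{(c)}^2$. Let $\Pi=\prod_c\prod_{a\in c}s_a^{k_c-1}$. On the torus $|s_a|=1$ we have $\prod_c\Delta_{(c)}^2=\pm\Pi\prod_c|\Delta_{(c)}|^2$, as in Dyson's constant term formula \cite{Dy}. Integrating over the torus,
\[
\int F_0\,\overline{F_1\Pi}=\pm\int|F_1|^2\prod_c|\Delta_{(c)}|^2\ne0 .
\]
So $F_0$ contains a monomial divisible by $\Pi$, and hence $\prod_a\partial_a^{\deg b_a}F_0\ne0$. Up to a nonzero factor, this is the part of lowest degree of $\prod_ab_a(\partial_a)F$. The lemma follows.

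\medskip\noindent{\em The comparison states.} For a monic polynomial $p$ write $\Xi_N[p]=\prod_ip(z_i)\,\Delta_N^m$. Let $N'=N-2n$ and
\[
\Theta=\Xi_{N'}[g^{2m-1}h],\qquad\Theta'=\Xi_{N'}[g^{2m}h].
\]
Let $y^0=(w_1,w_1,\dots,w_n,w_n)\in\mathbb C^{2n}$, and put
\[
{\cal B}=\prod_{a,j}\jb{y^0_a-w_j},\qquad
{\cal C}=e^{-\sum_a|y_a^0|^2/2}\prod_{a<b}\jb{y_a^0-y_b^0}^m\prod_{a,k}\jb{y_a^0-\eta_k}.
\]
Applying (\ref{ins}) successively at the points $y_a^0$ gives
\[
W(t)\asymp{\cal B}^{2t}{\cal C}^2Z_{N'}[(2m+t)u_g+u_h].
\]
By (\ref{point}), therefore,
\begin{equation}
\|\Theta'\|^2\asymp W(0)/{\cal C}^2,\qquad\|\Theta\|^2\asymp W(-1)\,{\cal B}^2/{\cal C}^2.\label{theta}
\end{equation}

The operator $(c_yF)(z_2,\dots)=e^{-|y|^2/2}F(y,z_2,\dots)$ annihilates a particle in a normalized coherent state. For $y\in\mathbb C^{2n}$ with all $y_a$ in the bulk let $\Phi_y=c_{y_1}^\dagger\cdots c_{y_{2n}}^\dagger\Theta$. Then
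\begin{equation}
\|\Phi_y\|\le C\|\Theta\|.\label{Phi}
\end{equation}
For odd $m$ this is the Pauli principle, with $C=1$. For even $m$, normal ordering bounds $\|\Phi_y\|$ by $C\max_I\|\prod_{a\in I}c_{y_a}\Theta\|$, where $I$ runs over the subsets of indices. Now
\[
c_y\Xi_N[p]=e^{-|y|^2/2}p(y)\,\Xi_{N-1}[(z-y)^mp].
\]
When $p$ has bounded degree and zeros in the bulk, (\ref{ins}) and (\ref{point}) bound the norm of this state by $C\|\Xi_N[p]\|$. Iteration gives (\ref{Phi}).

\medskip\noindent{\em The overlap.} Set the first $2n$ coordinates of $\Xi_N[h]$ equal to $y$, and take the scalar product with $\Theta'$ in the others. This gives the polynomial
\[
F(y)=\Delta_{2n}(y)^m\prod_ah(y_a)\;H(y),\qquad
H(y)=\Big\langle\Theta',\,\Xi_{N'}\Big[h\prod_a(z-y_a)^m\Big]\Big\rangle .
\]
In the last $N'$ coordinates, the adjoint of $\prod_ig^*(\partial_i)$ takes $\Theta$ into $\Theta'$. Consequently
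\begin{equation}
|\langle\Phi_y,\Psi\rangle|=e^{-\sum_a|y_a|^2/2}\Big|\prod_ag^*(\partial_{y_a})F(y)\Big|.\label{ov}
\end{equation}
The choice of $\Theta'$ ensures that $H(y^0)=\|\Theta'\|^2$ exactly.

Write $y=y^0+s$ and define
\[
\tilde H(s)=e^{-\sum_a\bar y_a^0s_a}H(y^0+s)/\|\Theta'\|^2,\qquad\text{so that }\tilde H(0)=1 .
\]
Fix $L$ and let $|s_a|\le L$. Moving the charges $m$ from $y_a^0$ to $y_a$ changes the pair terms of (\ref{En}) by a bounded amount. The Schwarz inequality, (\ref{plasma}) and (\ref{point}) then give, for $N$ large,
\[
|H(y)|\le C_L\|\Theta'\|^2e^{\sum_a(|y_a|^2-|y_a^0|^2)/2}.
\]
Hence $|\tilde H(s)|\le C_L'$ for $|s_a|\le L$. We further introduce
\begin{align*}
P(s)&=\prod_{a<b}\Big(\frac{s_b-s_a+y_b^0-y_a^0}{\jb{y_b^0-y_a^0}}\Big)^m\prod_{a,k}\frac{s_a+y_a^0-\eta_k}{\jb{y_a^0-\eta_k}},\\
{\cal L}&=\prod_{a,j}\frac{\partial_{s_a}+\bar y_a^0-\bar w_j}{\jb{y_a^0-w_j}} .
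\end{align*}
Commuting $e^{\sum_a\bar y_a^0s_a}$ through the derivatives turns (\ref{ov}) into
\begin{equation}
|\langle\Phi_y,\Psi\rangle|={\cal B}\,{\cal C}\,\|\Theta'\|^2\,e^{-\sum_a|s_a|^2/2}\,\big|{\cal L}(P\tilde H)(s)\big|.\label{ov2}
\end{equation}

\medskip\noindent{\em Absence of cancellation.} We claim that, for all large $N$ and all bulk positions,
\begin{equation}
\max_{|s_a|\le1}\big|{\cal L}(P\tilde H)(s)\big|\ge c.\label{nocancel}
\end{equation}
If not, the maximum tends to zero along some sequence of configurations with $N\to\infty$. By Montel's theorem we may assume that $\tilde H$ converges locally uniformly to an entire function $H_\infty$ with $H_\infty(0)=1$. We may also assume that each difference of two positions either converges, or tends to infinity in a limiting direction. Each linear factor of $P$ and of $\cal L$ then converges, in the first case to a factor of first order and in the second to a constant of modulus one. In the limit ${\cal L}_\infty(P_\infty H_\infty)$ vanishes on the unit polydisc, and hence identically, while $P_\infty H_\infty\not\equiv0$.

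Group together the quasi-electrons whose mutual distances stay bounded. A group of $k$ quasi-electrons corresponds to $2k$ variables $s_a$. The operator ${\cal L}_\infty$ has the form $\prod_ab_a(\partial_a)$, with $\deg b_a=k<2k$ in this group. After a constant shift of the variables, $P_\infty$ is divisible by the $m$th power of the Vandermonde determinant of each group. Since $m\ge2$ this contradicts the lemma, and (\ref{nocancel}) is proved.

Choose $s$ where the maximum is attained. From (\ref{ov2}), (\ref{Phi}) and (\ref{theta}),
\begin{equation}
\|\Psi\|^2\ge\frac{|\langle\Phi_y,\Psi\rangle|^2}{\|\Phi_y\|^2}\ge c\,\frac{{\cal B}^2{\cal C}^2\|\Theta'\|^4}{\|\Theta\|^2}\asymp\frac{W(0)^2}{W(-1)} .\label{low}
\end{equation}
This is the lower bound in (\ref{two}), and the proof of the theorem is complete.

Since the two bounds match, (\ref{low}) also shows that $|\langle\Phi_y,\Psi\rangle|\ge c\|\Phi_y\|\|\Psi\|$. In spite of the long tail found in ref.\cite{NM}, Laughlin's state thus keeps a finite overlap, as $N\to\infty$, with a state made of quasi-holes and of electrons added near the points $w_j$.

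\section{Berry phases.}

We consider in turn one quasi-electron, the exchange of two, and states which also contain quasi-holes. All loops are counterclockwise and lie in the bulk.

Let $I=\|\Psi\|^2$. It is nonzero by the theorem, so the Berry phase $\gamma=i\oint\langle\hat\Psi|d\hat\Psi\rangle$ of $\hat\Psi=\Psi/\|\Psi\|$ is defined. The state is holomorphic in $\bar w_j$ and in $\eta_k$, and therefore
\[
\gamma=-\operatorname{Im}\oint\Big(\sum_j\partial_{\bar w_j}\log I\;d\bar w_j+\sum_k\partial_{\eta_k}\log I\;d\eta_k\Big).
\]
When one quasi-particle goes around a circle of radius $r$, with the others fixed,
\begin{equation}
\gamma(r)=\pm\pi r\frac d{dr}\,\overline{\log I}.\label{circle}
\end{equation}
The bar denotes the mean over the circle. The upper sign applies to a quasi-electron and the lower sign to a quasi-hole.

\subsection{One quasi-electron.}

Take $n=1$, $n'=0$ and a circle with any center. The theorem gives $\overline{\log I}=r^2/m+O(1)$, up to a term independent of $r$. Since $\log I$ is subharmonic, its circular mean is convex in $\log r$. The derivative in (\ref{circle}) thus lies between the difference quotients formed with $r-1$ and $r+1$. For $r\ge2$ this yields
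\begin{equation}
\gamma(r)=\frac{2\pi}mr^2+O(r),\label{charge}
\end{equation}
uniformly in $N$. An electron in the coherent state $e^{\bar wz}$ has $\gamma=2\pi r^2$. The quasi-electron therefore carries $1/m$ of the electron charge. In particular, the additional terms of ref.\cite{KL} do not affect the charge for any $m\ge2$.

We add a heuristic remark. For $|w|\le R-1$ the integral (\ref{gram}) with $a=b=w$ equals $\log(R^2-|w|^2)$ plus a constant. If this dependence on $w$ were kept in $J$, the charge fraction near the center would be $1/m+1/(m^2N)$. For $m=3$ the correction is $0.11/N$, close to the fitted value $0.13/N$ of ref.\cite{KM}. A term of this size is below the accuracy of the theorem.

\subsection{Two quasi-electrons.}

Let $w_1=-w_2=re^{i\phi}$, with $\phi$ running from $0$ to $\pi$. Let $I_2(r)$ be the squared norm of this state, and $I_1(r)$ that of a single quasi-electron at radius $r$. After subtraction of the two single-particle contributions, the Berry phase of the exchange is $\pi\nu^{qe}(r)$, where
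\[
\nu^{qe}(r)=r^2\frac d{dr^2}\big(\log I_2-2\log I_1\big).
\]
This is the quantity computed in ref.\cite{KM}. For $1\le r_1<r_2$ define the logarithmic average
\[
\Av F=\frac1{\log(r_2/r_1)}\int_{r_1}^{r_2}F(r)\frac{dr}r .
\]
By the theorem, $\log I_2-2\log I_1=(2/m)\log\jb{2r}+O(1)$, up to a term independent of $r$. Hence
\begin{equation}
\Big|\Av\nu^{qe}-\frac1m\Big|\le\frac C{\log(r_2/r_1)}\qquad\text{for }1\le r_1<r_2\le(1-\epsilon)R,\label{stat}
\end{equation}
with $C$ independent of $N$. For two quasi-holes both the sign of the interaction and the sign in (\ref{circle}) are reversed, so the averaged exchange phase is $\pi/m$ in both cases. If the additional terms in (\ref{signed}) were dropped, the quasi-electron phase would be $-\pi/m$. Convexity also bounds $\nu^{qe}$ on compact intervals, uniformly in $N$. So if $\nu^{qe}(r)$ has a limit when first $N$ and then $r$ tend to infinity, that limit is $1/m$.

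We can now make the comparison with anyons which was missing in ref.\cite{KL}. For one-dimensional statistics parameter $\nu_1>-1$, the two-anyon position state in the lowest Landau level has a squared norm proportional to
\[
K_{\nu_1}(x)=\sum_{k\ge0}\frac{x^{2k}}{\Gamma(2k+1+\nu_1)}\asymp e^x(1+x)^{-\nu_1}.
\]
Here $x=2r^2/m$ for particles with $1/m$ of the electron charge \cite{KL}. The theorem shows that
\begin{equation}
I_2(r)/I_2(0)\asymp K_{-1/m}(2r^2/m),\qquad0\le r\le(1-\epsilon)R .\label{anyon}
\end{equation}
No other value of $\nu_1$ has this property uniformly in $N$. The estimate holds down to $r=0$, so the integer part of $\nu_1$ is fixed as well.

Laughlin's quasi-electrons thus correspond to the singular but normalizable anyon states with $\nu_1=-1/m$. This value was suggested in ref.\cite{KL} and left as a possibility in ref.\cite{KM}. The value $2-1/m$, found by state counting for interacting electrons \cite{JC}, is excluded for these wave functions.

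\subsection{Quasi-electrons and quasi-holes.}

Finally let one quasi-particle of the general state (\ref{Psi}) go around a circle of radius $r\in[r_1,r_2]$ with center $x$. Assume that none of the others lies in $r_1<|z-x|<r_2$, and that $k$ quasi-electrons and $k'$ quasi-holes are enclosed. The circular mean of $\log\jb{z-a}$ is $\log\max(r,|a-x|)+O(1)$. From (\ref{main}) and (\ref{circle}) we get, with errors $O(1/\log(r_2/r_1))$,
\begin{align}
\Av\Big(\gamma-\frac{2\pi}mr^2\Big)&\simeq\frac{2\pi}m(k-k')&&\text{for a moving quasi-electron},\label{mix1}\\
\Av\Big(\gamma+\frac{2\pi}mr^2\Big)&\simeq\frac{2\pi}m(k+k')&&\text{for a moving quasi-hole}.\label{mix2}
\end{align}
The first line is what one expects for anyons and their anti-particles. In the second line the term $k$ has the wrong sign, and for $m\ge3$ the discrepancy per quasi-electron is not a multiple of $2\pi$. The mixed states (\ref{Psi}) are therefore not states of anyons with $w_j$ and $\eta_k$ as coordinates. A possible explanation, which we have not proved, is that the quasi-electron displaces the hole by an amount inversely proportional to their distance. Such shifts are known for composite fermion quasi-particles \cite{JGJ}.

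\section{Conclusion.}

We have determined the norm of Laughlin's quasi-electron states up to a bounded factor, for every $m\ge2$. The terms whose role was left undecided in ref.\cite{KL} leave the charge unchanged and reverse the sign of the logarithmic interaction. The cancellation which occurs at $m=1$ is prevented by the double zero of the ground state at coinciding electrons. Among themselves the quasi-electrons have the averaged exchange phase $\pi/m$ and the one-dimensional parameter $-1/m$.

Two limitations should be noted. The constant in the lower bound comes from a compactness argument and is not explicit. Moreover, the error in (\ref{main}) is only shown to be bounded. The statistics is therefore established as a logarithmic average and not at each separation, and we cannot distinguish between the anyon position state and the $su(1,1)$ coherent state of ref.\cite{KL}. A pointwise result would seem to require decay of correlations, which is not expected when $m$ is so large that the plasma crystallizes. For $m=3$ the recent proof of the spectral gap \cite{gap} may provide a way to obtain it.

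\appendix
\section{Local estimates for the plasma.}

Here we prove (\ref{neut}) and (\ref{ins}). The identity in step 2 is a localized form of one used by Ameur \cite{Am}, see also ref.\cite{AR}. Microscopic density bounds, also obtained with a maximum principle, are given in ref.\cite{Th}.

Let $u$ be admissible and write $\E=\E_u$. With $Q$ from (\ref{Q}), define
\[
X(z)=m\sum_i\log|z-z_i|^2-Q(z),\qquad\nabla^2X=4\pi m\sum_i\delta_{z_i}-4\cdot1_D .
\]
The total charge vanishes, so $X$ has a finite limit at infinity and $\nabla X=O(|z|^{-2})$. Let $X_i$ be $X$ with the $i$th term omitted. Let $\tilde X$ be $X$ with $\log|\cdot|^2$ replaced by $\ell$, so that $0\le\tilde X-\chi*X\le1$.

We write $B(z,r)$ for a disc and $n(B)$ for the number of particles in $B$. Let $D^+=B(0,R+1)$ and
\[
M=1+\sup_{y\in D^+}\E\,n(B(y,1))\le N+1 .
\]
Fix $x$ with $|x|\le R+1$, and put
\[
\sigma(z)=\log(2+|z-x|),\qquad K=2m+A+3,\qquad S=\sup_z\big(X(z)-K\sigma(z)\big).
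\]

\medskip\noindent{\em Step 1.} We show that
\begin{equation}
e^S\le C\int_{D^+}e^{X-K\sigma}d^2y.\label{A1}
\end{equation}
The function $X(y)+|y-z|^2$ is subharmonic in $y$. For $z\in D$, the mean value inequality on $B(z,1)$ and Jensen's inequality bound $e^{X(z)-K\sigma(z)}$ by the right side of (\ref{A1}). For the exterior choose $x'$ with $|x'|\le R-1$ and $|x'-x|\le2$. Then $\log|z-x'|=\sigma(z)+O(1)$ for $|z|\ge R$. The function $X-K\log|z-x'|$ is subharmonic outside $D$ and tends to $-\infty$, so it is bounded there by its maximum on $|z|=R$.

\medskip\noindent{\em Step 2.} Let $\cal P$ be the probability density of the configuration, and ${\cal P}^{i,y}$ its value when $z_i$ is replaced by $y$. By Fubini's theorem,
\[
\E\sum_ie^{-3\sigma(z_i)}\int_{D^+}e^{-3\sigma(y)}\frac{{\cal P}^{i,y}}{\cal P}d^2y
=\Big(\int e^{-3\sigma}\Big)\,\E\sum_{z_i\in D^+}e^{-3\sigma(z_i)}\le CM .
\]
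We have
\[
\log({\cal P}^{i,y}/{\cal P})=X_i(y)-X_i(z_i)-\zeta(y)+\zeta(z_i)+u(y)-u(z_i).
\]
By (\ref{zeta}), $\zeta\ge0$ everywhere and $\zeta\le C$ on $D^+$. Also $\log(2+|y-z_i|)\le\sigma(y)+\sigma(z_i)$. With (\ref{adm}) this gives, for $y\in D^+$,
\[
\log({\cal P}^{i,y}/{\cal P})\ge X(y)-X_i(z_i)-(2m+A)\big(\sigma(y)+\sigma(z_i)\big)-C .
\]
Define $T\ge0$ by $e^T=1+\sum_ie^{S-X_i(z_i)-K\sigma(z_i)}$. Using (\ref{A1}) we conclude that
\begin{equation}
\E e^T\le CM,\qquad X_i(z_i)\ge S-T-K\sigma(z_i)\quad\text{for all }i.\label{A2}
\end{equation}

\medskip\noindent{\em Step 3.} The function $U(y)=X_i(y)+|y-z_i|^2$ is subharmonic. On the circle $|y-z_i|=2$ we have $X_i\le X$, so $U$ is at most $S_i=S+K\sigma(z_i)+C$ there, and hence on the whole disc. In particular
\begin{equation}
X_i(z_i)\le S+K\sigma(z_i)+C.\label{A3}
\end{equation}
The mean value inequality and (\ref{A2}) give
\[
\int_{B(z_i,2)}(S_i-U)\le4\pi\big(T+2K\sigma(z_i)+C\big),
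\]
with a nonnegative integrand. For $|z-z_i|\le1$ we have $\tilde X(z)\ge\chi*U(z)-C$. Since $\chi$ is bounded, there is a constant $K_1\ge1$ such that $\tilde X\ge S-K_1(1+T+\sigma)$ on the union $\Omega$ of the closed unit discs around the particles.

\medskip\noindent{\em Step 4.} Choose a disc $B'\subset D$ of radius $\sqrt{K_1}$, at bounded distance from $x$. Let $b(z)$ be the mean of $\log|z-y|$ over $y\in B'$. Then $b=\sigma+O(1)$, and outside $\Omega$,
\[
\nabla^2(\tilde X+K_1b)=-4\cdot1_D+2\cdot1_{B'}\le0 .
\]
The function $\tilde X+K_1b$ is continuous and tends to $+\infty$, so it attains its minimum on $\Omega$. Therefore
\begin{equation}
\tilde X(z)\ge S-C\big(1+T+\sigma(z)\big)\qquad\text{for all }z.\label{A4}
\end{equation}

\medskip\noindent{\em Step 5.} The function $S+K\sigma-X$ is nonnegative, and by (\ref{A4}) its convolution with $\chi$ is at most $C(1+T+\sigma)$. As $\chi\ge c$ on $B(0,1/2)$, a covering by such discs gives
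\[
\int_{B(z,3)}|X-S|\le C\big(1+T+\sigma(z)\big).
\]
Testing $\nabla^2X$ against a smooth cutoff gives the same bound for $n(B(z,2))$. Now subtract from $X-S$ the logarithmic potential of the part of $\nabla^2X$ in $B(z,2)$. The remainder is harmonic in that disc and obeys the same $L^1$ bound there. The interior gradient estimate then yields
\begin{equation}
n(B(z,2))+\int_{B(z,1)}|\nabla X|\le C\big(1+T+\sigma(z)\big)\qquad\text{for all }z.\label{A5}
\end{equation}
Take $z=x$ and use $\E T\le\log(CM)$. Since $x\in D^+$ was arbitrary, we get $M\le C(1+\log M)$. Hence $M\le C$ and $\E e^T\le C$.

\medskip\noindent{\em Neutrality.} A function $\varphi$ as in (\ref{neut}) is bounded, and integration by parts gives
\[
\sum_i\varphi(z_i)-\frac1{\pi m}\int_D\varphi=-\frac1{4\pi m}\int\nabla\varphi\cdot\nabla X .
\]
By (\ref{A5}) with $x=x_j$, we have $\E\int\jb{z-x_j}^{-3}|\nabla X|\le C$. This proves (\ref{neut}).

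\medskip\noindent{\em Insertion.} By Jensen's inequality, for any points $z_k$,
\[
e^{m\sum_k\ell_x(z_k)-|x|^2}\le C\int\chi(y-x)\prod_k|z_k-y|^{2m}e^{-|y|^2}d^2y .
\]
We integrate over $N-1$ particles and regard $y$ as the last one. Since $u(y)=u(x)+O(1)$,
\[
e^{u(x)-|x|^2}Z_{N-1}[u+m\ell_x]\le CZ_N[u]\,\E\,n(B(x,1))\le CZ_N[u].
\]

For the converse choose a constant $T_0$ such that $T\le T_0$ with probability at least $1/2$. On this event apply the integration by parts above to $\varphi=(L-|z-x|)_+$, with $L$ a large constant. By (\ref{A5}) the right side is at most $CL^2\log L$ in modulus, whereas $\int_D\varphi\ge cL^3$. So $L$ can be fixed such that some particle $z_i$ lies in $B(x,L)$. For this particle (\ref{A3}) and (\ref{A4}) give $X_i(z_i)\le\tilde X(x)+C$. Using $\zeta(z_i)\ge0$, $\zeta(x)\le C$ and (\ref{adm}), this implies
\[
e^{u(z_i)-|z_i|^2}\prod_{k\ne i}|z_i-z_k|^{2m}\le C\,e^{u(x)-|x|^2}\prod_{k\ne i}e^{m\ell_x(z_k)} .
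\]
We insert this in the integral over the event $T\le T_0$, integrate $z_i$ over $B(x,L)$, and sum over the $N$ choices of $i$. The result is
\[
\tfrac12Z_N[u]\le C\,e^{u(x)-|x|^2}Z_{N-1}[u+m\ell_x],
\]
which completes the proof of (\ref{ins}).

\begin{thebibliography}{99}
\bibitem{L} R.~B. Laughlin, Phys. Rev. Lett. {\bf 50} (1983) 1395.
\bibitem{LM} J.~M. Leinaas and J. Myrheim, Nuovo Cimento B {\bf 37} (1977) 1.
\bibitem{Hal} B.~I. Halperin, Phys. Rev. Lett. {\bf 52} (1984) 1583.
\bibitem{ASW} D. Arovas, J.~R. Schrieffer and F. Wilczek, Phys. Rev. Lett. {\bf 53} (1984) 722.
\bibitem{KL} H. Kj{\o}nsberg and J.~M. Leinaas, {\em On the anyon description of the Laughlin hole states}, Int. J. Mod. Phys. A {\bf 12} (1997) 1975, cond-mat/9606214.
\bibitem{KM} H. Kj{\o}nsberg and J. Myrheim, Int. J. Mod. Phys. A {\bf 14} (1999) 537, cond-mat/9805101.
\bibitem{JJ} G.~S. Jeon and J.~K. Jain, Phys. Rev. B {\bf 81} (2010) 035319.
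\bibitem{NAM} A. Nardin, E. Ardonne and L. Mazza, {\em Spin-statistics relation for quantum Hall states}, arXiv:2211.07788.
\bibitem{NM} A. Nardin and L. Mazza, {\em Laughlin's quasielectron as a non-local composite fermion}, arXiv:2306.13972.
\bibitem{LLR} G. Lambert, D. Lundholm and N. Rougerie, {\em Quantum statistics transmutation via magnetic flux attachment}, arXiv:2201.03518.
\bibitem{BBNY} R. Bauerschmidt, P. Bourgade, M. Nikula and H.-T. Yau, {\em Local density for two-dimensional one-component plasma}, arXiv:1510.02074.
\bibitem{AS} S. Armstrong and S. Serfaty, {\em Local laws and rigidity for Coulomb gases at any temperature}, arXiv:1906.09848.
\bibitem{Th} E. Thoma, {\em Overcrowding and separation estimates for the Coulomb gas}, arXiv:2210.05902; {\em A maximum principle for the Coulomb gas}, arXiv:2501.02733.
\bibitem{LLZ} G. Lambert, T. Lebl\'e and O. Zeitouni, {\em Law of large numbers for the maximum of the two-dimensional Coulomb gas potential}, arXiv:2303.09912.
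\bibitem{Pe} L. Peilen, {\em On the maximum of the potential of a general two-dimensional Coulomb gas}, arXiv:2403.00670.
\bibitem{Hor} L. H\"ormander, Acta Math. {\bf 113} (1965) 89.
\bibitem{BNSO} A. Bochniak, Z. Nussinov, A. Seidel and G. Ortiz, Commun. Phys. {\bf 5} (2022) 171.
\bibitem{Dy} F.~J. Dyson, J. Math. Phys. {\bf 3} (1962) 140.
\bibitem{JC} M.~D. Johnson and G.~S. Canright, Phys. Rev. B {\bf 49} (1994) 2947.
\bibitem{JGJ} G.~S. Jeon, K.~L. Graham and J.~K. Jain, Phys. Rev. Lett. {\bf 91} (2003) 036801.
\bibitem{gap} OpenAI, {\em A Fock-space inequality and the Laughlin spectral gap}, preprint (2026), github.com/openai/math.
\bibitem{Am} Y. Ameur, {\em A localization theorem for the planar Coulomb gas in an external field}, arXiv:1907.00923.
\bibitem{AR} Y. Ameur and J.~L. Romero, {\em The planar low temperature Coulomb gas: separation and equidistribution}, arXiv:2010.10179.
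\end{thebibliography}

\end{document}
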